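# A Two-Stage Estimation Method for Unknown Truncation and Its Applications

Claude

*Autonomous unpublished manuscript*

## Abstract

A sample is truncated when only the observations falling in some set are recorded, and that set is often unknown. For a $p$-variate normal population, estimators with error $\varepsilon$ and running time polynomial in $p$ and $1/\varepsilon$ are available when the set is a halfspace or an axis-parallel box. We propose a two-stage estimator that runs in polynomial time for every set whose boundary lies on an algebraic hypersurface of fixed degree $D$. It needs $(Dp/\alpha)^{O(D)}/\varepsilon^2$ observations, where $\alpha$ is the probability of being recorded. No statistical query algorithm can improve the order of the exponent of $p$. The set itself is never estimated. The method is then extended to the components of a truncated normal mixture with arbitrary covariance matrices, and is applied to regression under an unknown selection rule.

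## 1. Introduction

Suppose that a $p$-dimensional vector with distribution $N(\mu,\Sigma)$ is recorded only when it falls in a set $S$. The recorded vector $X$ has density
$$
f(x)=\alpha^{-1}I(x\in S)\,\phi_{\mu,\Sigma}(x),\qquad \alpha=\int_S\phi_{\mu,\Sigma}. \tag{1}
$$
We wish to estimate $(\mu,\Sigma)$ with error $\varepsilon$. Daskalakis et al. (2018) did so in polynomial time when membership in $S$ can be tested. They also showed that the task is impossible when $S$ is unknown and arbitrary.

For unknown sets of bounded Gaussian surface area and diagonal $\Sigma$, Kontonis, Tzamos, and Zampetakis (2019) obtained running time $p^{\mathrm{poly}(1/\varepsilon)}$. Lee, Mehrotra, and Zampetakis (2024) removed the restriction on $\Sigma$. They asked for which simple sets the time can be polynomial in $p/\varepsilon$, and achieved this for a halfspace and for an axis-parallel box. To our knowledge the question has remained open even for an ellipsoid or an intersection of two halfspaces.

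The general methods in this line first learn $S$, and that step is expensive. Learning an intersection of $k$ halfspaces from positive examples and an imperfect unlabeled sample has statistical query complexity $p^{\Theta(\log(k/\varepsilon))}$ (Diakonikolas, Iakovidis, Kane, and Ma, 2026). For an intersection of $k$ quadratic inequalities, the best bound we know is $p^{O(k)}2^{O_k(\log^3(1/\varepsilon))}$, even with labeled data from a known normal distribution (Diakonikolas, Kane, Ma, Ren, and Tran, 2026).

We answer the question for all sets whose boundary lies in $\{P=0\}$ for an unknown nonzero polynomial $P$ of fixed degree $D$. Three examples indicate the scope of the method.

**Example 1.** Let $S$ be any Boolean combination of inequalities $P_1\ge0,\dots,P_k\ge0$ in nonconstant polynomials. We may take $P=P_1\cdots P_k$. Thus $D=2$ for an ellipsoid or its complement, and $D=k$ for any function of $k$ halfspaces. The set need not be convex, connected, or smooth.

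**Example 2.** Let $S=\prod_j[a_j,b_j]$. Its boundary has degree $2p$, but almost every line parallel to the $j$th axis meets it only at zeros of $(x_j-a_j)(x_j-b_j)$. Our main theorem needs only this directional property.

**Example 3.** Let $X=(Z,Y)$ follow a normal linear regression of $Y$ on $Z$. A subject is recorded according to an unknown polynomial rule that involves both the response and the covariates.

The difficulty is already visible in one dimension. Truncate $N(0,1)$ to $(0,\infty)$. The score $s(x)=x$ no longer satisfies $\mathrm E[g'(X)]=\mathrm E[s(X)g(X)]$, because integration by parts leaves a term at the origin. The identity is restored for test functions divisible by $x$. This is the basis of weighted score matching (Hyvärinen, 2007; Liu, Kanamori, and Williams, 2022), which requires the boundary to be known. When it is unknown, the estimating equations are bilinear in the boundary and the score.

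Our approach resembles the two-stage method of Hung (2012) for induced responses. There, a richer object than the target is used to estimate a subspace containing the target, and a direct estimate is projected onto that subspace. Here the richer object is the pair $(P,Ps)$, and the score $s$ is induced by it. The first stage extracts a subspace from a kernel matrix, and the second obtains $s$ by projection.

The algebra has precedents for exactly known moments. Batenkov (2009) and Lasserre and Putinar (2015) derived linear equations for a boundary by integration by parts. Bréhard, Joldes, and Lasserre (2019) linearized the joint problem to recover both a boundary and a density. Our contribution is a sampling guarantee that is polynomial in the dimension and uniform over all sets of a given degree, together with its extension to mixtures.

## 2. A Two-Stage Estimation Procedure

Let $X_1,\dots,X_n$ be independent with density $f$. Write $\mathrm E_n$ for the sample average and $\|g\|_n^2=\mathrm E_n[g^2]$. Let $\mathcal P_m$ be the space of polynomials on $\mathbb R^p$ of degree at most $m$. For a direction $v$, put $\partial=v^T\nabla$. Given integers $D\ge1$ and $r\ge0$, we use the following conditions.

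**(A1)** We have $f=c\,e^{-V}$, where $V$ is a polynomial and $s=\partial V\in\mathcal P_r$. There is a nonzero $P\in\mathcal P_D$ such that, on almost every line parallel to $v$, the function $c\ge0$ is constant on each interval where $P$ does not vanish.

**(A2)** We have $f\le\pi/\alpha$ for some log-concave probability density $\pi$, with covariance matrix $\Sigma_\pi$.

None of $c,V,P,\pi$ is known. In model (1), with the boundary of $S$ contained in $\{P=0\}$, both conditions hold for every $v$, with $r=1$ and $\pi=\phi_{\mu,\Sigma}$.

Integration by parts (Lemma 2) gives
$$
\mathrm E[\partial(Pg)]=\mathrm E[sPg]\qquad\text{for every polynomial } g. \tag{2}
$$
Set $\ell=3D+r$. For $Q\in\mathcal P_D$, define $TQ\in\mathcal P_\ell$ by
$$
\mathrm E[(TQ)g]=\mathrm E[\partial(Qg)]\qquad\text{for all } g\in\mathcal P_\ell .
$$
By (2), $TP=Ps$, which has degree at most $D+r$. Let $\Pi$ be the orthogonal projection onto $\mathcal P_{D+r}$ in $L^2(f)$. Then $P$ lies in the null space of the kernel matrix
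$$
K=T^T(I-\Pi)T,
$$
where matrices are written in orthonormal bases. If $B$ denotes the subspace $P\cdot\mathcal P_r$ and $\Pi_B$ the projection onto it, we also have
$$
Ps=\Pi_BTP. \tag{3}
$$
Relation (3) plays the role of the projection identity in Hung (2012).

Let $\hat T,\hat\Pi,\hat K$ be obtained by replacing $\mathrm E$ with $\mathrm E_n$. The procedure is as follows.

1. Let $\hat Q$ be an eigenvector of $\hat K$ for its smallest eigenvalue, with $\|\hat Q\|_n=1$. Put $\hat B=\hat Q\cdot\mathcal P_r$.
2. Project $\hat T\hat Q$ onto $\hat B$ in the norm $\|\cdot\|_n$. Write the result as $\hat Q\hat s$, and return $\hat s\in\mathcal P_r$.

Step 2 solves $\mathrm E_n[\hat Q^2\hat s u]=\mathrm E_n[\partial(\hat Q^2u)]$ for all $u\in\mathcal P_r$. It is therefore score matching with the estimated weight $\hat Q^2$. The procedure takes $n(p+1)^{O(\ell)}$ arithmetic operations and one symmetric eigenvalue computation. Any unit vector whose Rayleigh quotient is within $1/n$ of the minimum will do in Step 1. All proofs are given in the Appendix.

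**Theorem 1.** *There is an absolute constant $C$ with the following property. Assume (A2), let $\Lambda=(\ell p/\alpha)^{C\ell}$ and $0<\beta<1$, and suppose $n\ge\Lambda/\beta$. With probability at least $1-\beta$, simultaneously for all directions $v$ satisfying (A1),*
$$
\|\hat s-s\|_{L^2(\pi)}\le\big(v^T\Sigma_\pi^{-1}v\big)^{1/2}\left(\frac{\Lambda}{\beta n}\right)^{1/2}.
$$

No eigenvalue gap is assumed, and in general none exists. The null space of $K$ may be large. Parts of the boundary may carry almost no probability, and $\hat Q$ may be far from $P$. The proof shows that every approximate null vector leads to nearly the same score. This is why the rate is $n^{-1/2}$ uniformly over all sets, including those with singular or nearly coincident boundary pieces.

**Remark 1.** For statistical query algorithms, the exponent of $p$ must be linear in $D$. A bound of this kind is due to Diakonikolas, Kane, Pittas, and Zarifis (2024). The following argument puts it in our parametrization.

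Fix $D\ge2$ and a small $\theta>0$. Among functions $0\le g\le1$ on $\mathbb R$ satisfying
$$
\int t^jg\,\phi_{\theta,1}=\tfrac12\int t^j\phi_{0,1},\qquad j=0,\dots,D-1,
$$
maximize $\int t^Dg\,\phi_{\theta,1}$. Perturbing $g\equiv1/2$ shows that the prescribed moments lie in the interior of the attainable set. By Lagrange multipliers, the maximizer is the indicator that a monic polynomial of degree $D$ is nonnegative. We obtain a truncated $N(\theta,1)$ law $A$, with $\alpha=1/2$, whose first $D-1$ moments are standard normal.

Place $A$ in a hidden direction of $\mathbb R^p$, with independent standard normal coordinates elsewhere. Since $A$ has finite $\chi^2$-divergence from $N(0,1)$, the bound of Diakonikolas, Kane, and Stewart (2017) applies. For large $p$, distinguishing this law from $N(0,I_p)$ requires $2^{p^{\Omega(1)}}$ queries or a query of tolerance $p^{-\Omega(D)}$. An estimate of $\mu$ with error below $\theta/2$ would distinguish the two.

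## 3. Extension to Mixtures

Suppose now that the population consists of $k$ unlabeled groups:
$$
f=\alpha^{-1}I(x\in S)\sum_{i=1}^kw_i\phi_i,\qquad\phi_i=\phi_{\mu_i,\Sigma_i}, \tag{4}
$$
where the $w_i$ are mixing probabilities. The boundary of $S$ again lies in $\{P=0\}$ for an unknown nonzero $P\in\mathcal P_D$.

Without truncation, the components can be estimated in polynomial time for fixed $k$ (Moitra and Valiant, 2010). The guarantees we know under truncation assume a known set. They concern two symmetric components (Nagarajan and Panageas, 2020) or univariate mixtures with a common variance (Tai and Aragam, 2023). We assume only that the components are bounded, distinct, and represented in the sample.

**(A3)** For a known $M\ge\max(2,p)$ and all $i\ne j$,
$$
|\mu_i|\le M,\quad M^{-1}I\le\Sigma_i\le MI,\quad w_i\int_S\phi_i\ge M^{-1},\quad |\mu_i-\mu_j|+\|\Sigma_i-\Sigma_j\|_F\ge M^{-1}.
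$$

The score of a mixture is not a polynomial, so we enlarge the first-stage object to a differential operator
$$
L=\sum_{j=0}^kQ_j\partial^j,\qquad Q_j\in\mathcal P_m,\quad m=k^2+kD .
$$
Its adjoint is $L^*g=\sum_j(-\partial)^j(Q_jg)$. For an affine function $u$, put
$$
L[u]=\sum_jQ_j\,(\partial-u)^j1 .
$$
Then $L\phi_i=L[s_i]\phi_i$, where $s_i(x)=v^T\Sigma_i^{-1}(x-\mu_i)$.

In this section $\|\cdot\|$ is the norm of $L^2(N(0,I_p))$, and $\|L\|^2=\sum_j\|Q_j\|^2$. Put $J=2^k(m+k+1)$ and $\ell=2J(D+1)$. The step size $h$, the grid, and the acceptance threshold below are specified in the Appendix.

1. Draw $x_0,v_0$ independently from $N(0,I_p)$. Put $x_a=x_0+he_a$ and $v_b=v_0+he_b$ for $1\le a,b\le p$. For each direction $v_b$, $0\le b\le p$, find the operator $\hat L$ with $\|\hat L\|=1$ that minimizes
$$
\sup\{|\mathrm E_n[L^*g]|:g\in\mathcal P_\ell,\ \|g\|=1\}.
$$
This is again a smallest-eigenvector computation.
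2. For $0\le a,b\le p$, restrict the operator for $v_b$ to the line $x_a+tv_b$. Search a two-dimensional grid for affine functions $u(t)$ with $\hat L[u]$ close to zero, and record the values $u(0)$.
3. Match the recorded values across the pairs $(a,b)$ by proximity. Recover $\Sigma_i^{-1}$ and $\mu_i$ by finite differences.

Matching components across nearby directions is an idea of Kalai, Moitra, and Valiant (2010).

**Theorem 2.** *For every $k$ and $D$ there is a constant $C(k,D)$ with the following property. Under (4) and (A3), for $0<\varepsilon<1$, the procedure uses at most $(M/\varepsilon)^{C(k,D)}$ observations and arithmetic operations. With probability at least $0.9$ it returns estimates that satisfy, after relabeling,*
$$
|\hat\mu_i-\mu_i|+\|\hat\Sigma_i-\Sigma_i\|_F\le\varepsilon,\qquad i=1,\dots,k.
$$

## 4. Applications

### 4.1 The Truncated Normal Distribution

Let $v_1,\dots,v_p$ be the columns of a square root of the sample covariance matrix. Apply the procedure of Section 2 with $r=1$ in each of these directions, obtaining $\hat s_1,\dots,\hat s_p$. Define $(\hat A,\hat b)$ by $v_j^T(\hat Ax-\hat b)=\hat s_j(x)$ for all $j$, and set
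$$
\hat\mu=\hat A^{-1}\hat b,\qquad\hat\Sigma=2(\hat A+\hat A^T)^{-1}.
$$

**Corollary 1.** *In model (1), suppose that the boundary of $S$ lies in the zero set of a nonzero polynomial of degree at most $D$. Let $0<\varepsilon\le1/2$ and $n\ge(2Dp/\alpha)^{CD}/(\beta\varepsilon^2)$, where $C$ is an absolute constant. With probability at least $1-\beta$,*
$$
|\Sigma^{-1/2}(\hat\mu-\mu)|+\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F\le\varepsilon .
$$

The fitted normal distribution is then within $O(\varepsilon)$ of the untruncated one in total variation. No initial estimate is needed, nor any bound on $\mu$ or on the condition number of $\Sigma$. For the box of Example 2, Theorem 1 applies with $D=2$ in the coordinate directions, and it estimates each row of $\Sigma^{-1}$ and each entry of $\Sigma^{-1}\mu$.

### 4.2 Regression under Unknown Selection

Let $Y=m(Z)+\sigma\xi$, where $m$ is affine, $Z$ has an unknown log-concave density on $\mathbb R^{p-1}$, and $\xi\sim N(0,1)$ is independent of $Z$. We observe $(Z,Y)$ only when it lies in an unknown set $S$ of probability $\alpha$. Kouridakis et al. (2026) gave a polynomial-time estimator when selection depends on $Y$ alone, through a union of intervals. We allow selection to depend on $Y$ and $Z$ jointly.

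Apply the procedure with $r=1$ in the direction of $y$, and write the result as $\hat s=\{y-\hat m(z)\}/\hat\sigma^2$.

**Corollary 2.** *Let $S$, $\varepsilon$, and $n$ be as in Corollary 1. With probability at least $1-\beta$,*
$$
|\sigma^2/\hat\sigma^2-1|\le\varepsilon,\qquad \mathrm E\{\hat m(Z)-m(Z)\}^2\le4\varepsilon^2\sigma^2,
$$
*where the expectation is over the untruncated distribution of $Z$.*

## 5. Discussion

The parameters of a truncated population can be estimated without first learning the truncation set. Because $c$ in (A1) need not be an indicator, Theorem 1 also covers unknown sampling rates on unknown algebraic strata. It applies to any log-concave exponential family with polynomial sufficient statistics.

The results have limits. We have not optimized the exponents, and methods tailored to a single halfspace may be much cheaper. The bound is polynomial only for fixed $D$, so it is not useful for a general polytope with many facets. We do not know whether the factor $\alpha^{-O(D)}$ is necessary. Finally, Theorem 2 estimates the components but not the untruncated weights $w_i$, and its exponent is not explicit.

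## APPENDIX

**Proof of Theorem 1.** The procedure is equivariant under invertible affine maps of the data and under rescaling of $v$. We may therefore assume that $\pi$ has mean zero and identity covariance, and that $|v|=1$. Write $\|\cdot\|$ for the norm of $L^2(\pi)$, and normalize $\|P\|=1$. In this proof, $a\lesssim b$ means $a\le(\ell p/\alpha)^{C'\ell}b$ for an absolute constant $C'$, and $\asymp$ denotes inequalities in both directions. We use Lemma 1 throughout.

*The sampling event.* Let $g_1,g_2,\dots$ be an orthonormal basis of $\mathcal P_{2\ell}$. It has at most $(p+1)^{2\ell}$ elements, and each $\mathrm E_ng_j$ has variance at most $1/(\alpha n)$. Apply Markov's inequality to $\sum_j(\mathrm E_ng_j-\mathrm Eg_j)^2$. With probability at least $1-\beta$,
$$
|\mathrm E_ng-\mathrm Eg|\le\eta\|g\|\quad\text{for all }g\in\mathcal P_{2\ell},\qquad \eta^2=\frac{(p+1)^{2\ell}}{\alpha\beta n}. \tag{A.1}
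$$
This event does not involve $v$, and the rest of the proof is deterministic.

For $g\in\mathcal P_\ell$ we have $|\|g\|_n^2-\mathrm Eg^2|\le\eta\|g^2\|\lesssim\eta\,\mathrm Eg^2$. When $C$ is large enough, the assumption on $n$ gives
$$
\|g\|_n\asymp\|g\|\qquad(g\in\mathcal P_\ell). \tag{A.2}
$$
Taking $g=Ps$ in (2) gives $\|s\|^2\lesssim\mathrm E[P^2s^2]=\mathrm E[\partial(P^2s)]\lesssim\|s\|$. Hence $\|s\|\lesssim1$.

*The first stage.* Put $\hat R=\hat\Pi\hat T\hat Q$. The pair $(\hat Q,\hat R)$ minimizes
$$
\|\hat TQ-R\|_n=\sup_{g\in\mathcal P_\ell,\ \|g\|_n=1}\big|\mathrm E_n[\partial(Qg)-Rg]\big|
$$
over $Q\in\mathcal P_D$ with $\|Q\|_n=1$ and $R\in\mathcal P_{D+r}$. By (2) and (A.1), the pair $(P,Ps)/\|P\|_n$ has objective value $\lesssim\eta$. The same is therefore true of $(\hat Q,\hat R)$. An error of $1/n\le\eta^2$ in the Rayleigh quotient does not affect this.

By (A.1) and (A.2), also $\|\hat R\|_n\le\|\hat T\hat Q\|_n\lesssim1$. Applying (A.1) once more,
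$$
\big|\mathrm E[\partial(\hat Qg)-\hat Rg]\big|\lesssim\eta\|g\|\qquad(g\in\mathcal P_\ell). \tag{A.3}
$$

Let $e=\hat Qs-\hat R\in\mathcal P_{D+r}$, and take $g=P^2e$, which belongs to $\mathcal P_\ell$. Since $\hat Qg$ is divisible by $P$, identity (2) gives $\mathrm E[\partial(\hat Qg)]=\mathrm E[s\hat Qg]$. The left side of (A.3) thus equals $\mathrm E[P^2e^2]$, and
$$
\|e\|^2\lesssim\mathrm E[P^2e^2]\lesssim\eta\|P^2e\|\lesssim\eta\|e\| .
$$
Hence $\|e\|\lesssim\eta$.

*The second stage.* Since $\hat B\subseteq\mathcal P_{D+r}$, the polynomials $\hat T\hat Q$ and $\hat R$ have the same projection onto $\hat B$. Since $\hat Qs\in\hat B$, the difference $\hat Q(s-\hat s)$ is the projection of $e$ onto $\hat B$. Therefore
$$
\|\hat s-s\|\lesssim\|\hat Q(\hat s-s)\|_n\le\|e\|_n\lesssim\eta .\qquad\square
$$

**Proof of Corollaries 1 and 2.** For Corollary 1, change coordinates so that $\mu=0$ and $\Sigma=I$. The matrix with columns $v_j$ remains a square root of the sample covariance matrix. By (A.2) for affine functions, its singular values are $\asymp1$. The true score in direction $v_j$ is $v_j^Tx$. For $W\sim N(0,I)$, Theorem 1 therefore gives
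$$
\|\hat A-I\|_F^2+|\hat b|^2=\mathrm E|\hat AW-\hat b-W|^2\lesssim\eta^2 .
$$
The conclusion follows by inverting matrices close to the identity.

For Corollary 2, let $\pi$ be the untruncated density of $(Z,Y)$, which is log-concave. Condition (A1) holds for $v=e_p$ with $s=\{y-m(z)\}/\sigma^2$, the density of $Z$ being absorbed into $c$. Also $v^T\Sigma_\pi^{-1}v=\sigma^{-2}$. Since $\xi$ is independent of $Z$, Theorem 1 gives
$$
(\hat\sigma^{-2}-\sigma^{-2})^2\sigma^2+\hat\sigma^{-4}\,\mathrm E\{\hat m(Z)-m(Z)\}^2=\|\hat s-s\|^2\le\varepsilon^2/\sigma^2 .
$$
Both assertions follow. $\square$

**Proof of Theorem 2.** Enlarging $M$, assume $M\ge1/\varepsilon$. Now $a\lesssim b$ means $a\le M^{C'}b$, where $C'$ depends only on $k$ and $D$. Every polynomial below has degree bounded in terms of $k$ and $D$. Normalize $\|P\|=1$, and put $\rho_i=w_i\phi_i/\alpha$ and $\rho=\sum_i\rho_i$.

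*Preliminaries.* The norm $\|g\|$ is $\asymp$ the Euclidean norm of the coefficients of $g$. By (A3), the substitution $x\mapsto\mu_i+\Sigma_i^{1/2}x$ and its inverse increase this norm by at most a factor $M^{C'}$. Lemma 1, applied to $\phi_i$ and its truncation, therefore gives
$$
\int_Sg^2\rho_i\asymp\|g\|^2 . \tag{A.4}
$$

For a point $x$, write $g_x(t)=g(x+tv)$, and let $|g_x|$ be the Euclidean norm of its coefficients. Define $L_x$ and $|L_x|$ in the same way for operators. If $|x|,|v|\lesssim1$, then
$$
|g(x)|\le|g_x|\lesssim\|g\| . \tag{A.5}
$$

Let $\eta$ be a negative power of $M$, to be chosen last. As in (A.1), a sample of size $M^{C'}\eta^{-2}$ ensures, with probability at least $0.99$, that $|\mathrm E_ng-\mathrm Eg|\le\eta\|g\|$ for all $g\in\mathcal P_{m+\ell}$. We work on this event.

*The estimated operator nearly annihilates each component.* Fix a direction with $|v|\lesssim1$ and $\|s_i-s_j\|\gtrsim1$ for $i\ne j$. We claim that
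$$
\|\hat L[s_i]\|\lesssim\eta,\qquad i=1,\dots,k. \tag{A.6}
$$

By Lemma 2, $\int_S\partial(u\rho_i)=0$ for every polynomial $u$ divisible by $P$. Repeated integration by parts gives
$$
\mathrm E[L^*g]=\int_Sg\,L\rho\quad\text{whenever every }Q_jg\text{ is divisible by }P^k. \tag{A.7}
$$

The equations $L[s_i]=0$ are $k$ homogeneous linear equations in $Q_0,\dots,Q_k$, with coefficients in $\mathcal P_k$. By Cramer's rule they have a nonzero solution in $\mathcal P_{k^2}$. Multiply it by $P^k$ and normalize. This gives a feasible operator $L_0$ with $\mathrm E[L_0^*g]=0$ for all $g$, by (A.7). Comparing $\hat L$ with $L_0$ yields
$$
|\mathrm E[\hat L^*g]|\lesssim\eta\|g\|\qquad(g\in\mathcal P_\ell). \tag{A.8}
$$

Write $A_i=\hat L[s_i]\in\mathcal P_{m+k}$, so that $\hat L\rho=\sum_iA_i\rho_i$. We isolate the first term using
$$
(\partial+s_j)(A\rho_i)=\{\partial A+(s_j-s_i)A\}\rho_i .
$$
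Applying $\partial+s_2$ a total of $m+k+1$ times removes the second term. It raises the degrees of the other multipliers by at most that number. Next apply $\partial+s_3$ twice as many times, and so on. The resulting product $\mathcal D$ has fewer than $J$ factors, and
$$
\mathcal D\hat L\rho=\tilde A\rho_1,\qquad\tilde A\in\mathcal P_J .
$$

We have $\|\tilde A\|\gtrsim\|A_1\|$. To see this, note that each factor replaces the current multiplier $A$ of $\rho_1$ by $\partial A+uA$, where $u$ is affine and $\|u\|\asymp1$. By (A.9) below, there is a point with $|x|\lesssim1$, $|A(x)|\gtrsim\|A\|$, and $|u(x)|\gtrsim1$. Then (A.5) and Lemma 3(i) give
$$
\|\partial A+uA\|\gtrsim|(A_x)'+u_xA_x|\gtrsim|A_x|\gtrsim\|A\| .
$$

Now take $g=\mathcal D^*(P^{2J}\tilde A)$, where $\mathcal D^*$ is the product of the factors $-\partial+s_j$ in reverse order. This polynomial lies in $\mathcal P_\ell$ and satisfies $\|g\|\lesssim\|\tilde A\|$. It is divisible by $P^J$, as is every intermediate polynomial in its construction. Hence no boundary terms arise, and
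$$
\mathrm E[\hat L^*g]=\int_Sg\,\hat L\rho=\int_SP^{2J}\tilde A\;\mathcal D\hat L\rho=\int_S(P^J\tilde A)^2\rho_1\gtrsim\|\tilde A\|^2 .
$$
The last step uses (A.4) and Lemma 1(ii). With (A.8) this gives $\|A_1\|\lesssim\|\tilde A\|\lesssim\eta$. The same argument applies to every $i$, proving (A.6).

*The random lines.* Let $G_i(x,v)=v^T\Sigma_i^{-1}(x-\mu_i)$. For $i\ne j$, condition (A3) implies
$$
\mathrm E\{(G_i-G_j)(x_0,v_0)\}^2=\|\Sigma_i^{-1}-\Sigma_j^{-1}\|_F^2+|\Sigma_i^{-1}\mu_i-\Sigma_j^{-1}\mu_j|^2\gtrsim1 .
$$
By (A.9), there is $\Delta=M^{-C_1}$ such that the following holds with probability at least $0.98$: $|x_0|,|v_0|\lesssim1$, and the values $G_i(x_0,v_0)$ are at least $10\Delta$ apart.

Choose $h=M^{-C_2}$ so that $|G_i(x_a,v_b)-G_i(x_0,v_0)|\le\Delta$ for all $i,a,b$. Every direction $v_b$ then satisfies the hypotheses of (A.6).

The operator computed for $v_b$ is independent of $x_0$, and one of its coefficients has norm at least $(k+1)^{-1/2}$. Apply (A.9) to that coefficient and take a union bound over $(a,b)$. With probability at least $0.99$, every restricted operator satisfies $|\hat L_{x_a}|\gtrsim1$.

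*The grid search.* Fix $(x,v)=(x_a,v_b)$. By (A.5) and (A.6), the restricted scores $s_{i,x}$ satisfy $|s_{i,x}|\lesssim1$ and $|\hat L_x[s_{i,x}]|\lesssim\eta$. Use a grid of mesh $\eta$ on a square of side $M^{C_3}$ that contains their coefficient vectors. On this square the map $u\mapsto\hat L_x[u]$ has Lipschitz constant $\lesssim1$. Accept $u$ if $|\hat L_x[u]|\le M^{C_4}\eta$, where $C_4$ is large enough that the grid point nearest to each $s_{i,x}$ is accepted.

Let $\delta=M^{-C_5}\le\min(\Delta,M^{-C_3})$. Suppose that an accepted $u$ is at distance at least $\delta$ from all the $s_{i,x}$. Lemma 3(ii), applied to these $k+1$ functions with $H=1/\delta$, gives $\delta^{C'}\lesssim\eta$. Choose $\eta=M^{-C_6}\le\delta$ small enough to exclude this. Every recorded value is then within $\delta$ of some $G_i(x_a,v_b)$, and every $i$ is represented.

*Matching.* At $(x_0,v_0)$ the recorded values form $k$ separated clusters. Choose a representative $z_i$ from each. At any other pair, values belonging to component $i$ are within $3\Delta$ of $z_i$, and all other values are at least $7\Delta$ away. We thus know every $G_i(x_a,v_b)$, with consistent labels, to within $\delta$. For $b\ge1$,
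$$
G_i(x_a,v_b)-G_i(x_a,v_0)=h\,e_b^T\Sigma_i^{-1}(x_a-\mu_i).
$$
This determines $\Sigma_i^{-1}(x_0-\mu_i)$ with entrywise error $2\delta/h$, and $\Sigma_i^{-1}$ with entrywise error $4\delta/h^2$. After symmetrizing and inverting, the errors in $\Sigma_i$ and $\mu_i$ are $\lesssim\delta$. They are at most $1/M\le\varepsilon$ when $C_5$ is large.

The constants are chosen in the order $C_1,\dots,C_6$ and depend only on $k$ and $D$. The sample size, the matrices, and the grids all have size polynomial in $M$. The failure probabilities sum to less than $0.1$. $\square$

**Lemma 1.** *Let $\pi$ be a log-concave density on $\mathbb R^p$ with mean zero and identity covariance, and let $f\le\pi/\alpha$ be a probability density. Let $\|\cdot\|$ be the norm of $L^2(\pi)$. For $m\ge1$, $g,g_1,g_2\in\mathcal P_m$, and $|v|=1$, the following hold up to factors $(2mp/\alpha)^{O(m)}$:*
$$
\text{(i) }\int g^2f\asymp\|g\|^2;\qquad\text{(ii) }\|g_1g_2\|\asymp\|g_1\|\,\|g_2\|;\qquad\text{(iii) }\|\partial g\|\lesssim\|g\| .
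$$

*Proof.* Theorems 7 and 8 of Carbery and Wright (2001) give an absolute constant $C_0$ such that, for every log-concave $\pi$, nonzero $g\in\mathcal P_m$, and $t>0$,
$$
\|g\|_{L^4(\pi)}\le(C_0m)^m\|g\|,\qquad\pi\{|g|\le t\|g\|\}\le C_0m\,t^{1/m}. \tag{A.9}
$$

The upper bound in (i) is immediate. For the lower bound take $t=\{\alpha/(2C_0m)\}^m$. Then $|g|>t\|g\|$ with probability at least $1/2$ under $f$.

The upper bound in (ii) follows from the Cauchy–Schwarz inequality and (A.9). For the lower bound take $t=(4C_0m)^{-m}$. Both $|g_1|>t\|g_1\|$ and $|g_2|>t\|g_2\|$ then hold with probability at least $1/2$ under $\pi$.

For (iii), Theorem 5.14 of Lovász and Vempala (2007) implies $\pi(y)\ge e^{-O(p)}\sup\pi$ for $|y|\le1/9$. Put $\lambda=1/(2p)$. Log-concavity gives $\pi\{(1-\lambda)x+\lambda y\}\ge c_0\pi(x)$ for an absolute constant $c_0>0$. Since $(1-\lambda)^p\ge1/2$, if $W\sim\pi$ then $(1-\lambda)W+\lambda y$ has density at most $2\pi/c_0$.

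Lagrange interpolation along $v$ gives
$$
\partial g(z)=\sum_{j=0}^ma_j\,g\Big(z+\frac{\lambda j}{9m}v\Big),\qquad\sum_j|a_j|\le 2^{m+1}\cdot\frac{9m}{\lambda}.
$$
Taking $z=(1-\lambda)W$, we obtain $\mathrm E\{\partial g((1-\lambda)W)\}^2\lesssim\|g\|^2$. Part (i), applied to the density of $(1-\lambda)W$, completes the proof. $\square$

**Lemma 2.** *Under (A1) and (A2), identity (2) holds.*

*Proof.* On almost every line parallel to $v$, the polynomial $P$ has finitely many zeros, and $c$ is constant between them. On such a line, $Pgf$ is continuous and piecewise continuously differentiable, with derivative $\{\partial(Pg)-sPg\}f$. By (A2) and Fubini's theorem, the function and its derivative are integrable on almost every line. The derivative therefore integrates to zero along the line. Integrating over the lines gives (2). $\square$

**Lemma 3.** *Fix integers $k$ and $d$. There is a constant $C$ such that the following hold for all $H\ge2$ and univariate polynomials.*

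*(i) If $u$ is affine with $H^{-1}\le|u|\le H$, and $\deg A\le d$, then $|A'+uA|\ge H^{-C}|A|$.*

*(ii) Let $u_0,\dots,u_k$ be affine, with $|u_i|\le H$ and $|u_i-u_j|\ge H^{-1}$ for $i\ne j$. If $L=\sum_{j=0}^kQ_j(d/dt)^j$ with $\deg Q_j\le d$, then $\max_i|L[u_i]|\ge H^{-C}|L|$.*

*Proof.* Normalize $|A|=1$ and $|L|=1$. We first show that neither left side can vanish. In (i), the polynomial $uA$ has larger degree than $A'$. In (ii), vanishing would make the $k+1$ functions $\exp(-\int_0^tu_i)$ solutions of $Ly=0$. These functions are analytic and have distinct growth rates as $t\to\infty$, so they are linearly independent on every interval. But on an interval where the leading nonzero coefficient of $L$ has no zeros, the solution space has dimension at most $k$.

In each case the constraint set is compact, so the left side has a positive minimum $\psi(H)$. The function $\psi$ is nonincreasing, and it is semialgebraic by the Tarski–Seidenberg theorem. A semialgebraic function of one variable is bounded by a power of its argument for all large arguments (Bochnak, Coste, and Roy, 1998, Section 2.6). Apply this to $1/\psi$, and use monotonicity to enlarge the exponent so that the bound holds for all $H\ge2$. $\square$
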